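\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LF}{L(\mathbb{F}_\infty)}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\ap}{\mathrm{ap}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sR}{\mathsf{R}}

\begin{document}
\title[Free products and free Araki--Woods factors]{Free products of hyperfinite von Neumann algebras and free Araki--Woods factors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{AMS subject classification: Primary: 46L54; secondary: 46L10, 46L36.}
\thanks{Keywords: Type III factor, Free product, Free Araki--Woods factor, Hyperfinite von Neumann algebra, Almost periodic state.}

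\begin{abstract}
We prove that every non-tracial free product of hyperfinite von Neumann algebras with respect to almost periodic states is a free Araki--Woods factor, up to a finite dimensional summand. Conversely, almost periodicity is necessary for such an isomorphism, state-preserving or not, as soon as the modular operator has three linearly independent eigenvectors.
\end{abstract}
\maketitle

\section{Introduction}

A non-tracial free product $(M,\varphi)=(M_1,\varphi_1)\star(M_2,\varphi_2)$ is the direct sum of a finite dimensional algebra and a full type III factor $M_c$. Ueda proved this in \cite{U11a}, and asked there (\S\S5.4) whether $M_c$ is one of Shlyakhtenko's free Araki--Woods factors \cite{Sh} when both $M_i$ are hyperfinite. For almost periodic states he then showed \cite[Theorem 3]{U16}, extending Dykema's work \cite{D97}, that $M_c$ has the expected centralizer $\LF$ and the expected discrete core. The purpose of this paper is to identify the factor $M_c$ itself.

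Firstly, we answer the question affirmatively for all hyperfinite algebras and all almost periodic states, with a state-preserving isomorphism; see Theorem \ref{T-main}. The closest earlier results are those of Hartglass and Nelson \cite{HN}, which followed Houdayer's work \cite{H07} on $2\times2$ matrices. They settled the finite dimensional case, which we use. They also treated direct sums of type I factors, of infinite tensor products of finite dimensional algebras with product states, and of certain amplifications of free group factors and free Araki--Woods factors. This leaves out general almost periodic states, and it leaves out altogether the hyperfinite type III$_0$ factors that are not infinite tensor products. Our proof rests on a free absorption property of arbitrary almost periodic free products, which reduces the problem to a condition on each $M_i$ separately.

Secondly, we show that the discrete core alone cannot detect this structure. There is a full type III$_1$ factor with discrete core $\LF\,\bar\otimes\,B(\ell^2)$ that is neither a free Araki--Woods factor nor obtained from a free product of hyperfinite algebras. This answers negatively the question raised after \cite[Corollary 4]{U16}; see Proposition \ref{P-example}.

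Thirdly, we study the converse. For state-preserving isomorphisms, almost periodicity is necessary by a theorem of Boutonnet and Houdayer \cite{BH}, so that version of the question is now completely answered (Corollary \ref{C-state}). For arbitrary $*$-isomorphisms, Houdayer, Shlyakhtenko and Vaes \cite[\S7]{HSV} proved necessity when the centralizer $M_\varphi$ has no amenable direct summand. We prove it as soon as $\Delta_\varphi$ has three linearly independent eigenvectors; see Theorem \ref{T-converse}. This allows the centralizer to be abelian or even finite dimensional. The new ingredient is a rigidity property of $\varphi$ under automorphisms close to the identity. We do not settle the problem for arbitrary $*$-isomorphisms when $\Delta_\varphi$ has at most two independent eigenvectors; see Remark \ref{R-open}.

The main results are stated and proved in \S2, apart from two propositions whose proofs occupy \S3 and \S4.

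\section{Main Results}

\subsection{Preliminaries}
All von Neumann algebras have separable preduals and carry faithful normal states, which we often suppress. The symbol $\cong$ means a \emph{state-preserving} $*$-isomorphism. Subalgebras are unital unless otherwise stated, and \emph{invariant} means globally invariant under the modular group. For a non-zero projection $q$ in the centralizer $N_\psi$ of $(N,\psi)$, the corner $qNq$ carries the normalized restriction of $\psi$. We write $Q=A\star_DB$ when the invariant subalgebras $A,B$ generate $Q$ and are free with respect to the state-preserving expectation onto $D\subseteq A\cap B$. The associativity rule $(A\star_DB)\star_BC=A\star_DC$, for $D\subseteq B\subseteq C$, is used without comment.

An element $x\in N$ is \emph{homogeneous of degree} $\gamma>0$ if $\sigma^\psi_t(x)=\gamma^{it}x$ for all $t$. Then $\psi(xy)=\gamma\psi(yx)$ for all $y$, and the polar part of $x$ has the same degree. Let $\Sp(N)$ be the set of degrees of non-zero homogeneous elements, and let $N_\ap$ be the von Neumann algebra they generate. The eigenvectors of $\Delta_\psi$ span $L^2(N_\ap)$, and $\psi$ is almost periodic exactly when $N=N_\ap$. A finite dimensional invariant subalgebra has homogeneous matrix units.

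Throughout \S2, \emph{$(M,\varphi)=(M_1,\varphi_1)\star(M_2,\varphi_2)$, where $M_1,M_2\neq\C$ and at least one $\varphi_i$ is not tracial.} Since $\Delta_\varphi$ is a direct sum of tensor products, $M_\ap=(M_1)_\ap\star(M_2)_\ap$. For a non-trivial countable subgroup $\Lambda$ of $\R_+^\times$, we denote by $T_\Lambda$ the almost periodic free Araki--Woods factor with $\Sp(T_\Lambda)=\Lambda$, equipped with its free quasi-free state. We use the following known facts.

\begin{itemize}
\item[(A)] (\cite[Theorem 4.1]{U11a}, \cite[Theorem 2.1, Corollary 3.1]{U11b}) $M=M_d\oplus M_c$, where $M_d$ is finite dimensional and $M_c$ is a full factor of type III$_\lambda$, $\lambda\neq0$, with T-set $\{t\,|\,\sigma_t^{\varphi}=\mathrm{Id}\}$. Let $\varphi_c$ be the normalized restriction of $\varphi$ to $M_c$. The factor $M_c$ has an almost periodic state if and only if both $\varphi_i$ are almost periodic. In that case $(M_c)_{\varphi_c}$ is a II$_1$ factor, and $\Sp(M_c)$ is the group $\Gamma$ generated by $\Sp(M_1)\cup\Sp(M_2)$.
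\item[(B)] (\cite{Sh}) A non-tracial almost periodic free Araki--Woods factor is $\cong T_\Lambda$, where $\Lambda$ is generated by the eigenvalues of the defining representation, whatever their multiplicities. Its centralizer is $\LF$. A countable free product of $T_{\Lambda_k}$'s is $\cong T_\Lambda$ with $\Lambda$ generated by the $\Lambda_k$, and $T_\Lambda\star L(\mathbb F_r)\cong T_\Lambda$ for $1<r\le\infty$.
\item[(C)] (\cite[Theorems A, B]{HN}) If $F_1,F_2\neq\C$ are finite dimensional and not both tracial, then $F_1\star F_2\cong T_\Lambda\oplus C$ for some $\Lambda$ and some finite dimensional $C$. If $F$ is finite dimensional and $\Sp(F)\subseteq\Lambda$, then $F\star T_\Lambda\cong T_\Lambda$. If $\Sp(F)$ generates $\Lambda$, then also $F\star\LF\cong T_\Lambda$.
\item[(D)] (\cite[\S\S1.3]{HN}) If $(P,\psi)$ is almost periodic with factorial centralizer and $q\in P_\psi$ is a non-zero projection, then $P\cong T_\Lambda$ if and only if $qPq\cong T_\Lambda$.
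\end{itemize}

\begin{lemma}\label{L-basic} Consider any $(P,\psi)$.
\begin{itemize}
\item[(1.1)] For each $\gamma\in\Sp(P)\setminus\{1\}$ there is a finite dimensional invariant subalgebra $F$ with $\Sp(F)=\{\gamma^{-1},1,\gamma\}$.
\item[(1.2)] If $P_\psi$ is a factor, $\gamma\in\Sp(P)$, and $e,f\in P_\psi$ are projections with $\psi(f)=\gamma\psi(e)$, then there is a partial isometry of degree $\gamma$ from $e$ to $f$.
\item[(1.3)] If $P_\psi$ is a factor, finite dimensional invariant subalgebras $F\cong F'$ are conjugate by a unitary of $P_\psi$.
\item[(1.4)] If $P\cong T_\Lambda$ and $F\subseteq P$ is finite dimensional and invariant, then $P=F\star T'$ with $T'\cong T_\Lambda$.
\end{itemize}
\end{lemma}
\begin{proof}
(1.1) We may assume $\gamma<1$. If $v\neq0$ is a partial isometry of degree $\gamma$, then $e=v^*v\wedge(vv^*)^\perp$ is non-zero because $\psi(vv^*)<\psi(v^*v)$. The supports of $ve$ are orthogonal, so $F=W^*(1,ve)$ works.

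(1.2) Fix $x\ne0$ of degree $\gamma$. For non-zero projections $e',f'\in P_\psi$ there are $a,b\in P_\psi$ with $f'axbe'\neq0$. Taking polar parts, a maximality argument exhausts one of $e,f$, and hence both.

(1.3) Take corresponding homogeneous matrix units $e^k_{ij},f^k_{ij}$ and partial isometries $w_k\in P_\psi$ from $e^k_{11}$ to $f^k_{11}$. The required unitary is $\sum_{k,i}f^k_{i1}w_ke^k_{1i}$.

(1.4) By (C), some copy of $F$ has such a free complement. Apply (1.3).
\end{proof}

The next lemma is a form of Dykema's compression trick \cite[Theorem 1.2]{D93}.

\begin{lemma}\label{L-corner} Let $Q=A\star_DB$ and let $q$ be a projection in the centralizer of $D$. If $D$ and $qBq$ generate $B$, then $qQq=qAq\star_{qDq}qBq$.
\end{lemma}
\begin{proof} Freeness passes to the corners because $q\in D$. The algebra $Q$ is generated by $A$ and $qBq$, and the compression by $q$ of a word in these is a word in $qAq$ and $qBq$.
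\end{proof}

\subsection{Free absorption associated with free products}
Let $\mathcal A_\Lambda$ be the class of all $(N,\psi)$ with $N\star T_\Lambda\cong T_\Lambda$. The following criterion needs no hyperfiniteness. An absorption result related to its Step 1, under restrictions on the states, is \cite[Theorem 4.3]{H07}.

\begin{proposition}\label{P-absorb} Assume that both $\varphi_i$ are almost periodic, and let $\Gamma$ be as in {\rm(A)}. Then $(M_c,\varphi_c)\cong T_\Gamma$ if and only if both $(M_i,\varphi_i)$ belong to $\mathcal A_\Gamma$.
\end{proposition}
\begin{proof}
We first find a non-zero projection $q\in(M_c)_{\varphi_c}$ such that
\begin{equation}\label{Eq-absorb}
qMq\cong q(M\star T_\Gamma)q.
\end{equation}

\emph{Step 1.} By (1.1) there are non-trivial finite dimensional invariant subalgebras $F_i\subseteq M_i$, not both tracial. By (C), $N:=F_1\vee F_2=T_0\oplus C$ with $T_0\cong T_\Lambda$. Let $q$ be the unit of $T_0$. It lies in $M_\varphi$, and $q\le1_{M_c}$ since $T_0$ is diffuse. By (B) write $T_0=T'\star K$ with $T'\cong T_\Lambda$ and $K\cong\LF$, and set $N':=T'\oplus C$.

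By (C), $T'$ contains an invariant copy of $F_iq$. So (1.3) gives unitaries $u_i$ in the centralizer of $N$ with $u_iF_iu_i^*\subseteq N'$. Since $M_i$ is free from $N$ over $F_i$, the algebra $u_iM_iu_i^*$ is free from $N$ over $u_iF_iu_i^*$. Thus $A_i:=N'\vee u_iM_iu_i^*$ satisfies $M_i\vee N=A_i\star_{N'}N$. Therefore
\[
M=(M_1\vee N)\star_N(M_2\vee N)=M'\star_{N'}N,\qquad M':=A_1\star_{N'}A_2 .
\]
Lemma \ref{L-corner} gives $qMq=qM'q\star_{T'}T_0=qM'q\star K$. Hence $P:=qMq$ satisfies $P\cong P\star\LF$.

\emph{Step 2.} By (A) and (1.2), $\Sp(P)=\Gamma$. For $\gamma\in\Gamma\setminus\{1\}$ choose $F_\gamma\subseteq P$ as in (1.1), and write $P\star\LF=P\star(\bigstar_\gamma K_\gamma)$ with $K_\gamma\cong\LF$. By (C) and (1.4), $F_\gamma\vee K_\gamma=F_\gamma\star T'_\gamma$ with $T'_\gamma\cong T_{\gamma^{\mathbb Z}}$. So
\[
P\vee K_\gamma=P\star_{F_\gamma}(F_\gamma\vee K_\gamma)=P\star T'_\gamma .
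\]
These algebras are free over $P$. Hence $P\cong P\star\LF=P\star(\bigstar_\gamma T'_\gamma)\cong P\star T_\Gamma$.

\emph{Step 3.} Choose a finite dimensional subalgebra $F_c$ of the II$_1$ factor $(M_c)_{\varphi_c}$ in which $q$ has full central support. Then $F:=M_d\oplus F_c$ and $qMq$ generate $M$. Applying Lemma \ref{L-corner} to $M\star T_\Gamma=(F\star T_\Gamma)\star_FM$, we get
\[
q(M\star T_\Gamma)q=q(F\star T_\Gamma)q\star_{qFq}qMq .
\]
By (C), (D) and (1.4), the first algebra on the right equals $T''\star qFq$ with $T''\cong T_\Gamma$. So the right-hand side is $\cong T_\Gamma\star P\cong P$, which proves Eq.\eqref{Eq-absorb}.

Both $M_c$ and $M\star T_\Gamma$ have factorial centralizers by (A). So (D) and Eq.\eqref{Eq-absorb} show that $M_c\cong T_\Gamma$ if and only if $M_1\star M_2\star T_\Gamma\cong T_\Gamma$. The latter clearly holds when both $M_i$ are in $\mathcal A_\Gamma$. Conversely, if it holds, then $T_\Gamma$ is $\cong$ the free product of infinitely many copies of $M_1\star M_2\star T_\Gamma$, which absorbs each $M_i$.
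\end{proof}

\subsection{Structural results for almost periodic states}
To apply the criterion we need hyperfiniteness in a form compatible with the state. The proof of the next proposition is given in \S3.

\begin{proposition}\label{P-AFD} A hyperfinite von Neumann algebra with an almost periodic state is generated by an increasing sequence of finite dimensional invariant subalgebras.
\end{proposition}

Our main theorem is the following.

\begin{theorem}\label{T-main} Assume that each $M_i$ is a countable direct sum of algebras of the following kinds{\rm:}
\begin{itemize}
\item[(i)] hyperfinite von Neumann algebras{\rm;}
\item[(ii)] at most countably infinite amplifications of interpolated free group factors{\rm;}
\item[(iii)] almost periodic free Araki--Woods factors.
\end{itemize}
Let $\varphi_1,\varphi_2$ be arbitrary almost periodic states on them, not both tracial. Then $(M_c,\varphi_c)\cong T_\Gamma$, where $\Gamma$ is the group generated by the point spectra of $\Delta_{\varphi_1}$ and $\Delta_{\varphi_2}$.
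\end{theorem}

For the converse we use the theorem of Boutonnet and Houdayer \cite{BH}:
\begin{itemize}
\item[(E)] In any free Araki--Woods factor with its free quasi-free state, every invariant hyperfinite subalgebra lies in the almost periodic part.
\end{itemize}
The map $M_i\to M_i1_{M_c}$ intertwines the modular groups and has finite dimensional kernel. So (E) and Theorem \ref{T-main} give the next corollary.

\begin{corollary}\label{C-state} Let both $M_i$ be hyperfinite. Then $(M_c,\varphi_c)$ is isomorphic to a free Araki--Woods factor with its free quasi-free state if and only if both $\varphi_i$ are almost periodic.
\end{corollary}

Two lemmas are needed for Theorem \ref{T-main}. The first takes the place of the standard embeddings used in \cite{D93}, \cite{HN}.

\begin{lemma}\label{L-tower} Let $N$ be generated by invariant subalgebras $\C=N_0\subseteq N_1\subseteq\cdots$ with $N_n=N_{n-1}\star_{F_n}C_n$, where $F_n$ is finite dimensional and $C_n\in\mathcal A_\Gamma$. Then $N\in\mathcal A_\Gamma$.
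\end{lemma}
\begin{proof}
Write $T_\Gamma=\bigstar_{k\geq1}T^{(k)}$ with $T^{(k)}\cong T_\Gamma$, and put $P_n:=N_n\vee T_\Gamma\subseteq N\star T_\Gamma$. We construct invariant subalgebras $Q_k\supseteq T^{(k)}$ with $Q_k\cong T_\Gamma$ and
\[
P_n=Q_1\star\cdots\star Q_n\star T^{(n+1)}\star T^{(n+2)}\star\cdots\qquad(n\geq0).
\]
Suppose this holds for $n-1$. Then $P_{n-1}\cong T_\Gamma$, and $P_{n-1}=T^{(n)}\star R$, where $R$ is the free product of the other components. Since $\Sp(F_n)\subseteq\Gamma$, (C) and (1.3) give a unitary $u$ in the centralizer of $P_{n-1}$ such that $T^{(n)}=uF_nu^*\star T'$ with $T'\cong T_\Gamma$. Conjugating $P_n=C_n\star_{F_n}P_{n-1}$ by $u$, we obtain
\[
P_n=uC_nu^*\star_{uF_nu^*}(uF_nu^*\star T'\star R)=uC_nu^*\star T'\star R .
\]
Thus $Q_n:=uC_nu^*\vee T'\cong C_n\star T_\Gamma\cong T_\Gamma$ completes the induction. The $Q_k$ are free and generate $N\star T_\Gamma$, which is therefore $\cong T_\Gamma$.
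\end{proof}

\begin{lemma}\label{L-sums} Let $(N,\psi)$ be almost periodic with $\Sp(N)\subseteq\Gamma$. Let $q_k\in N_\psi$ be non-zero projections whose central supports in $N$ form a partition of unity. If $q_kNq_k\in\mathcal A_\Gamma$ for all $k$, then $N\in\mathcal A_\Gamma$.
\end{lemma}
\begin{proof}
Suppose first that $N=Nq\oplus C$ with $Nq\in\mathcal A_\Gamma$ and $C$ finite dimensional. By Lemma \ref{L-corner}, (C) and (D),
\[
q(N\star T_\Gamma)q=Nq\star q\big((\C q\oplus C)\star T_\Gamma\big)q\cong T_\Gamma .
\]
Hence $N\in\mathcal A_\Gamma$ by (A) and (D).

In general, extend $\{q_k\}$ to a maximal family $\{v_n\}$ of non-zero homogeneous partial isometries with orthogonal ranges, each $v_n^*v_n$ lying under some $q_k$. Since homogeneous elements span a dense subspace, $\sum_nv_nv_n^*=1$. Enumerate the family so that each $q_k$ precedes the other members whose initial projections lie under it. Put $r_n:=\sum_{j\le n}v_jv_j^*$ and $N_n:=r_nNr_n+\C r_n^\perp$. Fix $n$, write $r:=r_{n-1}$, and define
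\[
\begin{cases}
C_n:=\C r+q_kNq_k+\C r_n^\perp,\quad F_n:=W^*(1,r)&\text{if $v_n=q_k$},\\
C_n:=W^*(1,r,v_n),\quad F_n:=W^*(1,r,v_n^*v_n)&\text{otherwise}.
\end{cases}
\]
Then $C_n\in\mathcal A_\Gamma$, by the first paragraph or by (C). Moreover $N_n=N_{n-1}\vee C_n$ and $rC_nr\subseteq F_n$.

If $a\in N_{n-1}\ominus F_n$ and $c\in C_n\ominus F_n$, then $a=rar$, $E_{C_n}(a)=0$ and $rcr=0$. So an alternating word vanishes when it has an interior letter from $C_n$, and the remaining words $ac$, $ca$, $cac'$ have zero expectation. Thus $N_n=N_{n-1}\star_{F_n}C_n$, and Lemma \ref{L-tower} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T-main}]
By Proposition \ref{P-absorb} and Lemma \ref{L-sums}, it suffices to show that each summand $(N,\psi)$ of $M_i$ of kind (i), (ii) or (iii) lies in $\mathcal A_\Gamma$.

In case (i), take the sequence $N_n$ from Proposition \ref{P-AFD}. Lemma \ref{L-tower} applies with $F_n=N_{n-1}$ and $C_n=N_n$, by (C).

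In cases (ii) and (iii), $N$ is a full factor. Let $\chi$ be its trace or its free quasi-free state. By \cite[Lemma 4.2]{C74}, the cocycle $c_t=[D\psi:D\chi]_t$ is, up to a character of $\R$, the restriction of a continuous function on a compact group in which $\R$ has dense image. So it has a non-zero Fourier--Bohr coefficient $x$, and $c_t\sigma_t^\chi(x)=\alpha^{it}x$ for some $\alpha>0$. The polar part $v$ of $x$ satisfies $q:=vv^*\in N_\psi$, $p:=v^*v\in N_\chi$, and $\psi(vyv^*)=\alpha\chi(y)$ for $y\in pNp$. Hence $qNq$ is $\cong$ a tracial interpolated free group factor or, by (D), some $T_\Lambda$ with $\Lambda\subseteq\Gamma$. Both lie in $\mathcal A_\Gamma$ by (B), and so does $N$ by Lemma \ref{L-sums}.
\end{proof}

\subsection{Discrete cores and free Araki--Woods factors}
In \cite[Theorem 3]{U16}, case (iii) allows any full factor with discrete core $\LF\,\bar\otimes\,B(\ell^2)$. Our stronger conclusion is false in that generality. Other crossed products that are not free Araki--Woods factors appear in \cite{HT}.

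\begin{proposition}\label{P-example} For every countable dense subgroup $\Lambda$ of $\R_+^\times$ there is a full type III$_1$ factor $N$ with Sd-invariant $\Lambda$ and discrete core $\LF\,\bar\otimes\,B(\ell^2)$ that does not embed with expectation into any free Araki--Woods factor. It is not a direct summand of any free product of two hyperfinite von Neumann algebras.
\end{proposition}
\begin{proof}
Let $\theta$ be R\u{a}dulescu's continuous trace-scaling action of $\R_+^\times$ on $P=\LF\,\bar\otimes\,B(\ell^2)$ \cite{R}, and put $K:=P\rtimes_\theta\Lambda$ with canonical unitaries $u_\gamma$. Cutting the dual weight by a projection of trace one, we see that $K$ is a type III$_1$ factor with an almost periodic state whose centralizer is $\LF$ and for which $\Sp(K)=\Lambda$. Let $N:=K\star L(\mathbb Z)$. By (A) and \cite[Proposition 9, (9.1)]{U16}, $N$ is a full factor with Sd-invariant $\Lambda$ and centralizer $\LF\star\LF$, so its discrete core is as stated.

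The action $\theta$ extends continuously to $K$, with $\theta_\gamma=\mathrm{Ad}\,u_\gamma$ for $\gamma\in\Lambda$. If $\gamma_n\to1$ in $\Lambda\setminus\{1\}$, then $\mathrm{Ad}\,u_{\gamma_n}\to\mathrm{Id}$ while $u_{\gamma_n}\to0$ weakly. So $K$ is neither full nor hyperfinite. But free Araki--Woods factors are $\omega$-solid \cite{HRa}, so their non-hyperfinite subfactors with expectation are full. This proves the first assertion. The second follows from the first, (A) and Theorem \ref{T-main}, since $N$ has an almost periodic state.
\end{proof}

\subsection{Structural results for other states}
We now drop the requirement that isomorphisms preserve the states. Automorphism groups carry the $u$-topology. The next proposition is proved in \S4.

\begin{proposition}\label{P-rigid} Assume that $M_1$ is diffuse and hyperfinite, that $(M_2)_\ap\neq\C$, and that $\dim M_\ap\geq3$. Then
\[
\inf_{t\in\R}\big|\varphi\big([D(\varphi\circ\beta^{-1}):D\varphi]_t\big)\big|\longrightarrow1\qquad\text{as $\beta\to\mathrm{Id}$ in $\mathrm{Aut}(M)$}.
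\]
\end{proposition}

\begin{theorem}\label{T-converse} Let both $M_i$ be hyperfinite, and assume that $\Delta_\varphi$ has at least three linearly independent eigenvectors. Then $M_c$ is $*$-isomorphic to a free Araki--Woods factor if and only if both $\varphi_i$ are almost periodic.
\end{theorem}
\begin{proof}
Sufficiency is Theorem \ref{T-main}. Suppose that $M_c$ is a free Araki--Woods factor and that $\varphi_1$ is not almost periodic. If some $(M_i)_\ap$ is trivial, we take $i=1$. Thus $(M_2)_\ap\neq\C$ in all cases. By (A), $M_c$ is of type III$_1$.

\emph{Step 1: reduction.} Let $M_1z$ be the diffuse part of $M_1$. All states on atomic algebras are almost periodic, so the state on $M_1z$ is not. We have $z\le1_{M_c}$, so $zMz$ is $*$-isomorphic to $M_c$. If $z\neq1$, Lemma \ref{L-corner} gives
\[
zMz=M_1z\star z\big((\C z\oplus M_1z^\perp)\vee M_2\big)z .
\]
The last algebra has infinite dimensional centralizer, because $zfz$ has infinite spectrum for a non-trivial projection $f\in(M_2)_{\varphi_2}$. Replacing $M$ by $zMz$, and no longer assuming $M_2$ hyperfinite, we may suppose that Proposition \ref{P-rigid} applies and that $M=\Gamma(H_\R,U)''$. Let $\chi$ be the free quasi-free state. By (B) we may assume that every non-trivial eigenvalue of $U$ has infinite multiplicity.

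\emph{Step 2: automorphisms near the identity.} Let $\alpha_s$ be the automorphism of $\Gamma(H_\R\oplus H_\R,U\oplus U)''$ induced by rotation through the angle $s$. Put $\Phi_s:=E_M\circ\alpha_s\!\upharpoonright_M$; it acts on the $n$-particle space as $(\cos s)^n$. We claim that $\Phi_s$ is a pointwise $\sigma$-weak limit of $\chi$-preserving automorphisms $\beta_k$ of $M$.

Write $H_\R=H_0\oplus H_1$, where $H_0$ consists of the fixed vectors. On $H_1$ there is an orthogonal complex structure $I$ commuting with $U$. Since there is no eigenvalue of finite multiplicity, there are also symmetries $S_k\to0$ weakly that commute with $U$ and $I$. The orthogonal operators $\cos s+(\sin s)IS_k$ tend weakly to $\cos s$, and their second quantizations prove the claim for $\Gamma(H_1)''$. For a unit vector $e\in H_0$, the restriction of $\Phi_s$ to $\Gamma(\R e)''=L^\infty[-2,2]$ is a Markov operator, hence a weak limit of measure-preserving automorphisms \cite{Br}. Take the free product of all these automorphisms, with $e$ running over an orthonormal basis of $H_0$. The implementing unitaries are direct sums of tensor products, so they converge weakly as required.

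We have $\|\beta_k(x)-x\|_\chi^2\to2\chi(x^*x)-2\chi(x^*\Phi_s(x))$. So if $s$ is small, $\beta_k$ eventually lies in any given neighborhood of $\mathrm{Id}$. With $c_t:=[D\varphi:D\chi]_t$ we have $[D(\varphi\circ\beta_k^{-1}):D\varphi]_t=\beta_k(c_t)c_t^*$. Proposition \ref{P-rigid} therefore gives
\begin{equation}\label{Eq-uniform}
\inf_{t\in\R}\big|\varphi(\Phi_s(c_t)c_t^*)\big|\longrightarrow1\qquad(s\to0).
\end{equation}

\emph{Step 3: comparison of $\varphi$ and $\chi$.} The continuous core $\cM$ of $M$ is a II$_\infty$ factor. It contains the one-parameter groups $\lambda_\chi(t)$ and $\lambda_\varphi(t)=c_t\lambda_\chi(t)$, which generate $L_\chi(\R)$ and $L_\varphi(\R)$. Extend $\alpha_s$ and $\Phi_s$ to the cores so that they fix $L_\chi(\R)$; then $\Phi_s$ is a positive operator on $L^2(\cM)$ for small $s$. Take a projection $p\in L_\varphi(\R)$ of trace one, and put $u_t:=\lambda_\varphi(t)p$. Then
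\[
\Tr\big(u_t^*\,\alpha_s(\lambda_\varphi(t))\,p\big)=\varphi(\Phi_s(c_t)c_t^*),
\]
and this is within $\|\alpha_s(p)-p\|_2$ of the non-negative number $\Tr(u_t^*\alpha_s(u_t))$. By Eq.\eqref{Eq-uniform}, $\varepsilon_s:=\sup_t\|\alpha_s(u_t)-u_t\|_2\to0$. The element $x_s$ of least $2$-norm in the closed convex hull of $\{\alpha_s(u_t)u_t^*\}$ satisfies $\|x_s-p\|_2\le\varepsilon_s$ and $\alpha_s(b)x_s=x_sb$ for $b\in L_\varphi(\R)p$. Hence $\alpha_s\to\mathrm{Id}$ uniformly on the unit ball of $L_\varphi(\R)pq$, for every non-zero projection $q\in M_\varphi$.

By \cite[Theorem 4.3]{HRi}, a subalgebra of a finite corner of $\cM$ on whose unit ball $\alpha_s$ converges uniformly intertwines into $L_\chi(\R)$ in Popa's sense. (As $\cM$ is a factor, the unit of the corner can be moved into $L_\chi(\R)$.) By \cite[Corollary 3.2]{HSV}, the intertwining $L_\varphi(\R)pq\preceq_\cM L_\chi(\R)$ yields a non-zero partial isometry $v\in M$ with $v^*v\in qM_\varphi q$ and $vv^*\in M_\chi$, such that $\varphi(v^*v\,\cdot\,)$ is proportional to $\chi(v\,\cdot\,v^*)$. By maximality there are such $v_j$ and scalars $\mu_j>0$ with
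\[
\sum_jv_j^*v_j=1,\qquad\varphi(v_j^*v_jx)=\mu_j\,\chi(v_jxv_j^*)\quad(x\in M).
\]

\emph{Step 4.} We finish as in \cite[\S7]{HSV}. Choose $\Lambda$ containing all $\mu_j$, and put $(M',\chi'):=(M,\chi)\star T_\Lambda$. This is a free Araki--Woods factor with its free quasi-free state, and its centralizer is a II$_1$ factor by (B). Choose a partition of unity $f_j$ in that centralizer with $\chi'(f_j)=\varphi(v_j^*v_j)$. By (1.2) there are partial isometries $s_j$ of degree $\mu_j$ from $v_jv_j^*$ to $f_j$. The unitary $W:=\sum_js_jv_j$ satisfies $\chi'(WxW^*)=\varphi(E_M(x))$ for $x\in M'$. So $WM_1W^*$ is an invariant hyperfinite subalgebra of $(M',\chi')$, and it is $\cong(M_1,\varphi_1)$. By (E), $\varphi_1$ is almost periodic, a contradiction.
\end{proof}

\begin{remark}\label{R-open}{\rm
Theorem \ref{T-converse} applies, for instance, when $\varphi_1$ has trivial centralizer and $M_2$ is $L(\mathbb Z)$, $\C^3$ or $M_2(\C)$ with any state. Its hypothesis fails only when one state has trivial centralizer and the almost periodic part of the other algebra has dimension at most two. In that case Corollary \ref{C-state} rules out a state-preserving isomorphism with a free Araki--Woods factor. We expect that there is no $*$-isomorphism at all, but we have not proved it.}
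\end{remark}

\section{Hyperfiniteness along modular automorphism groups}

We prove Proposition \ref{P-AFD} by adapting Popa's proof \cite{P86} of Connes's theorem to homogeneous elements. (For extremal states on the injective III$_1$ factor, see also \cite{HN24}.) Let $(N,\psi)$ be hyperfinite and almost periodic, with cyclic vector $\xi$. Distances refer to $\|x\|_\psi=\psi(x^*x)^{1/2}$. If $x$ has degree $\gamma$, then $\|x^*\|_\psi^2=\gamma\|x\|_\psi^2$ and $\|yx\|_\psi\le\gamma^{-1/2}\|x\|\,\|y\|_\psi$.

\begin{lemma}\label{L-local} Let $D\subseteq N_\psi$ be a finite dimensional abelian subalgebra, $X=X^*$ a finite set of homogeneous elements, and $\varepsilon>0$. There is a non-zero finite dimensional invariant $*$-subalgebra $F$, whose unit $s$ may differ from $1$, such that $s$ commutes with $D$, $Ds\subseteq F$, and
\[
\sum_{x\in X}\dist(x-s^\perp xs^\perp,F)^2\le\varepsilon\,\psi(s).
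\]
\end{lemma}
\begin{proof}
We have $x-s^\perp xs^\perp=xs+sxs^\perp$, and $\|sxs^\perp\|_\psi^2\le\gamma^{-1}\dist(x^*s,F)^2$ if $x$ has degree $\gamma$. Since $\varepsilon$ is arbitrary, it suffices to arrange $\sum_x\dist(xs,F)^2\le3\varepsilon\psi(s)$.

Let $A\supseteq D$ be a MASA of $N_\psi$. It is a MASA of $N$. Indeed, $A'\cap N$ is invariant, hence generated by homogeneous partial isometries $v$. Both supports of such a $v$ lie in $A$ and so commute with $v$. They are therefore equal, and a non-zero $v$ has degree $1$.

\emph{Step 1: a F{\o}lner projection.} Let $\hat\psi$ be the canonical weight on $\langle N,e_A\rangle$, given by $\hat\psi(xe_Ay)=\psi(xy)$. Its centralizer $\mathcal C$ consists of the elements commuting with $\Delta_\psi$, and $\hat\psi$ is a semifinite trace on $\mathcal C$. For $x$ of degree $\gamma$ and $T\in\mathcal C$,
\begin{equation}\label{Eq-weight}
\hat\psi(xe_Ax^*T)=\gamma\langle Tx\xi,x\xi\rangle .
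\end{equation}
Let $\mathcal K$ be the convex set of finite sums $h=\sum_kx_ke_Ax_k^*$ with homogeneous $x_k$ and $\hat\psi(h)=1$. By Eq.\eqref{Eq-weight} and the Hahn--Banach theorem, the states $\hat\psi(h\,\cdot\,)$, $h\in\mathcal K$, are weak$^*$ dense in the state space of $\mathcal C$.

Let $\omega$ be the composition of $\psi$ with a norm one projection of $B(L^2(N))$ onto $N$. For $v$ of degree $\gamma$ and $T\in\mathcal C$ we have
\[
\omega(vTv^*)=\gamma\,\omega(Tv^*v),\qquad\hat\psi(hvTv^*)=\gamma\,\hat\psi(v^*hvT).
\]
By Day's convexity argument there are $h\in\mathcal K$ making $\|v^*hv-v^*vh\|_1$ arbitrarily small for all $v$ in any given finite set of homogeneous elements. This includes unitaries of $N_\psi$. Averaging over the symmetries of $D$, we may assume that each $x_k$ has its range under a minimal projection of $D$.

Let $v$ be a homogeneous partial isometry, and put $e_1=v^*v$, $e_2=vv^*$ and $h_j=e_jhe_j+e_j^\perp he_j^\perp$. We can make $\|h-h_1\|_1$, $\|h-h_2\|_1$ and $\|v^*h_2v-e_1h_1\|_1$ as small as we like. Write $f_a(h)=1_{(a,\infty)}(h)$. Then $\int_0^\infty\|f_a(h)\|_2^2\,da=1$, and the inequalities of Connes \cite{C76} and Powers--St{\o}rmer give
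\[
\int_0^\infty\|f_a(h)-f_a(k)\|_2^2\,da\le\|h-k\|_1^{1/2}\big(\|h\|_1^{1/2}+\|k\|_1^{1/2}\big).
\]
Apply this to the three pairs above, noting that $f_a(v^*h_2v)=v^*f_a(h_2)v$ and $f_a(e_1h_1)=e_1f_a(h_1)$. We obtain $f=f_a(h)\neq0$ with $\|v^*fv-e_1f\|_2/\|f\|_2$ as small as we like, simultaneously for finitely many $v$. Then $\hat\psi(fv^*(1-f)vf)/\hat\psi(f)$ is also small. Each $x\in X$ is a linear combination of homogeneous partial isometries, so we may assume
\[
\sum_{x\in X}\hat\psi(fx^*(1-f)xf)\le\varepsilon\hat\psi(f).
\]

The matrix $(E_A(x_k^*x_l))$ over $A$ is block diagonal with respect to the degrees and the minimal projections of $D$. Diagonalizing each block over $A$, we get $f=\sum_{i=1}^nb_ie_Ab_i^*$. Here $b_i\in N$ has some degree $\gamma_i$, $b_i=d_ib_i$ for a minimal projection $d_i\in D$, and $E_A(b_i^*b_j)=\delta_{ij}p_i$ with projections $p_i\in A$. By Eq.\eqref{Eq-weight} the last inequality reads
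\begin{equation}\label{Eq-Folner}
\sum_{x,i}\gamma_i\|\eta_{x,i}\|_\psi^2\le\varepsilon\sum_i\gamma_i\psi(p_i),\qquad\eta_{x,i}:=xb_i-\sum_jb_jE_A(b_j^*xb_i).
\end{equation}

\emph{Step 2: localization.} Keep the $b_i$ fixed and let $\delta>0$ be small. For a non-zero projection $q\in A$ put $c^q_{x,ji}:=\psi(b_j^*xb_iq)/\psi(q)$ and
\[
r(q):=\sum_{i,j}\|qb_i^*b_jq-\delta_{ij}p_iq\|_\psi^2+\sum_{x,i,j}\|(E_A(b_j^*xb_i)-c^q_{x,ji})q\|_\psi^2 .
\]
As $A$ is a MASA contained in $N_\psi$, we have $\sum_kq_kyq_k\to E_A(y)$ along finite partitions of unity in $A$. So there is such a partition, refining the $p_i$, with $\sum_kr(q_k)\le\delta^2$. Summing over $k$ and using Eq.\eqref{Eq-Folner}, we find a member $q$ of the partition with
\begin{equation}\label{Eq-local}
\sum_{x,i}\gamma_i\|\eta_{x,i}q\|_\psi^2+\delta^{-1}r(q)<2\varepsilon\sum_{i\in I}\gamma_i\psi(q),\qquad I:=\{i\,|\,q\le p_i\}.
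\end{equation}
Thus $I\neq\emptyset$ and $r(q)=O(\delta)\psi(q)$. Also $b_iq=0$ for $i\notin I$.

For $i\in I$ define successively $a_i:=(1-\sum_{j<i}v_jv_j^*)b_iq$ and $v_i:=a_ig(a_i^*a_i)$, where $g(t)=t^{-1/2}1_{[1/2,\infty)}(t)$. The $v_i=d_iv_i$ are partial isometries of degree $\gamma_i$ with orthogonal ranges. By induction on $i$, the quantities $\|a_i-b_iq\|_\psi$, $\|a_i^*a_i-q\|_\psi$, $\|v_i-b_iq\|_\psi$ and $\|q-v_i^*v_i\|_\psi$ are all $o(1)\psi(q)^{1/2}$ as $\delta\to0$. Multiplying on the right by $q':=\bigwedge_iv_i^*v_i$, we may assume that $v_i^*v_i=q'$ for all $i\in I$, where $\psi(q')=(1-o(1))\psi(q)$.

Let $F$ be the span of the matrix units $v_iv_j^*$. It is invariant, its unit $s$ commutes with $D$, $Ds\subseteq F$, and $\psi(s)=\sum_{i\in I}\gamma_i\psi(q')$. Finally
\[
\dist(xs,F)^2\le\Big\|xs-\sum_{i,j\in I}c^q_{x,ji}v_jv_i^*\Big\|_\psi^2=\sum_{i\in I}\gamma_i\Big\|xv_i-\sum_{j\in I}c^q_{x,ji}v_j\Big\|_\psi^2,
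\]
and the element inside the last norm is within $o(1)\psi(q)^{1/2}$ of $\eta_{x,i}q$. For small $\delta$, Eq.\eqref{Eq-local} gives the required bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P-AFD}]
Let $D,X,\varepsilon$ be as above. Consider families of non-zero finite dimensional invariant $*$-subalgebras $F_j$ whose units $s_j$ are orthogonal, commute with $D$ and satisfy $Ds_j\subseteq F_j$, and for which
\[
\sum_{x\in X}\dist\Big(x-s^\perp xs^\perp,\bigoplus_jF_j\Big)^2\le\varepsilon\psi(s),\qquad s:=\sum_js_j .
\]
Take a maximal one. If $s\neq1$, apply Lemma \ref{L-local} to $s^\perp Ns^\perp$, $Ds^\perp$ and the $s^\perp xs^\perp$. The new error terms lie in $s^\perp Ns^\perp$ and are orthogonal to the old ones, so the family can be enlarged. Hence $s=1$. Keeping finitely many $F_j$ and using $D$ on the remaining projection, we see that $X$ is approximated arbitrarily well by finite dimensional invariant subalgebras containing $D$.

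Now let $N_n$ be a finite dimensional invariant subalgebra with homogeneous matrix units $e^k_{ij}$, and put $e:=\sum_ke^k_{11}$. Apply the above to $eNe$, to $D=\sum_k\C e^k_{11}$, and to the elements $e^k_{1i}xe^l_{j1}$, $x\in X$, obtaining $F\supseteq D$. Then $N_{n+1}:=\sum e^k_{i1}Fe^l_{1j}$ is a finite dimensional invariant subalgebra that contains $N_n$ and approximates $X$ as well as we like. Letting $X$ exhaust a countable total set of homogeneous elements proves the proposition.
\end{proof}

\section{A proof of Proposition \ref{P-rigid}}

The idea is that hyperfiniteness of $\beta(M_1)$ forces the Connes cocycle to begin or end with a letter from $M_1$, while the cocycle also nearly commutes with $M_\ap$. Three eigenvectors are enough to make these two conditions incompatible, except for scalars. The first step is in the spirit of Popa's asymptotic orthogonality \cite{P83}. Its main tool is the Cotlar identity of Mei and Ricard \cite{MR}, whose free Hilbert transforms were applied to central sequences in \cite{HI}.

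\subsection{Words in the continuous core}
If $(M_1)_\ap=\C$, put $D:=\C$. Otherwise let $D$ be a two dimensional subalgebra of $(M_1)_{\varphi_1}$. Put $Y:=D\vee M_2$, so that $M=M_1\star_DY$, and let $\mathcal Y$ be the linear span of the homogeneous elements of $Y$. Then
\begin{equation}\label{Eq-three}
\dim\mathcal Ye=\dim e\mathcal Y\geq3\qquad\text{for each minimal projection $e\in D$}.
\end{equation}
For $D=\C$ this is the hypothesis $\dim M_\ap\geq3$. Otherwise $ef_0e$ has infinite spectrum for a non-trivial projection $f_0\in(M_2)_{\varphi_2}$.

Let $\xi$ be the cyclic vector of $\varphi$. Let $\sL$ (resp.\ $\sR$) be the projection of $L^2(M)$ onto the closed span of the reduced words in $M_1\ominus D$ and $Y\ominus D$ whose first (resp.\ last) letter lies in $Y\ominus D$.

The core $\cM=M\rtimes_{\sigma^\varphi}\R$, with canonical unitaries $\lambda(t)$ and trace $\Tr$, is the free product of the cores $\cM_1$ of $M_1$ and $\cM_2$ of $Y$, amalgamated over $\mathcal D=D\otimes L(\R)$ \cite[Theorem 5.1]{U99}. Let $E$ be the expectation onto $\mathcal D$. The map $xg\mapsto x\xi\otimes g$ identifies $L^2(\cM)$ with $L^2(M)\otimes L^2(L(\R))$. The operators $\sL\otimes1$ and $\sR\otimes1$ are then the corresponding projections for reduced words in $\cM$, and we denote them again by $\sL$ and $\sR$. Put $\bar\sL:=\sL+E$.

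\begin{lemma}\label{L-Cotlar} There is a universal constant $C$ such that, for contractions $a,b\in\cM\cap L^2(\cM)$,
\[
\|\sL\sR(ab^*)\|_2\le C\big(\|\bar\sL a\|_2+\|\bar\sL b\|_2+\|\sL\sR(aa^*)\|_2+\|\sL\sR(bb^*)\|_2\big).
\]
\end{lemma}
\begin{proof}
Let $\delta$ be the sum in parentheses. By Kaplansky's density theorem we may assume that $a$ and $b$ are finite sums of words. Subtracting $E(a)$ and $E(b)$ changes each product by $O(\delta)$. So we may instead assume that $a,b$ are sums of reduced words and have norm at most $2$. Then
\begin{equation}\label{Eq-Cotlar}
\sL\sR(ab^*)=\sL\big(a(\sL b)^*\big)+\sR\big((\sL a)b^*\big)-(1-E)\big((\sL a)(\sL b)^*\big).
\end{equation}
Indeed, for reduced words $a,b$, every reduced word occurring in $ab^*$ begins in the same algebra as $a$ or ends in the same algebra as $b^*$. This gives Eq.\eqref{Eq-Cotlar} in each of the four cases for the first letters of $a$ and $b$.

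Taking $b=a$, we get $\|(1-E)((\sL a)(\sL a)^*)\|_2=O(\delta)$. Also $0\le E((\sL a)(\sL a)^*)\le E(aa^*)\le4$, so this expectation has $2$-norm at most $2\|\sL a\|_2$. Hence $\|\sL a\|_4^2=O(\delta)$, and likewise $\|\sL b\|_4^2=O(\delta)$. By H\"older's inequality, all three terms on the right of Eq.\eqref{Eq-Cotlar} are $O(\delta)$.
\end{proof}

Fix a projection $p\in L(\R)$ with $\Tr(p)=1$. The algebra $p\cM_1p$ is finite and hyperfinite.

\begin{lemma}\label{L-spread} For every $m$ there are unitaries $y_1,\dots,y_m$ of $p\cM_1p$ such that $\sum_j\|\bar\sL(y_jx)\|_2^2\le2$ for all $x\in\cM$ with $\|x\|\le1$ and $\|x\|_2\le1$.
\end{lemma}
\begin{proof}
The corner of $M_1$ given by a minimal projection of $(M_1)_{\varphi_1}$ is diffuse with trivial centralizer, hence is a type III$_1$ factor. So, by the Connes--St{\o}rmer theorem \cite{CS}, $\varphi_1$ is a norm limit of states with diffuse centralizers. This gives unitaries $a_k\in M_1$ with $a_k\to0$ weakly and $\|[a_k,\varphi_1]\|\to0$. Then $\|[a_k,p]\|_2\to0$, so $pa_kp$ is within $o(1)$ of a unitary of $p\cM_1p$. Also $\|E(a_kx)\|_2\to0$ for all $x\in L^2(\cM_1)$, since $D$ is finite dimensional. We can therefore choose the $y_j$ inductively with $\|E(y_iy_j^*)\|_2\le m^{-2}$ for $i\neq j$.

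The projection $\bar\sL$ commutes with left multiplication by $\mathcal D$, and $\bar\sL y\bar\sL=E(y)\bar\sL$ for $y\in\cM_1$. Let $S$ be the sum to be estimated, and put $z:=\sum_jy_j^*\bar\sL(y_jx)$. Then $S=\langle z,x\rangle\le\|z\|_2$, and
\[
\|z\|_2^2=S+\sum_{i\neq j}\big\langle\bar\sL\big(E(y_iy_j^*)y_jx\big),\bar\sL(y_ix)\big\rangle\le S+1 .
\]
Hence $S\le2$.
\end{proof}

\subsection{Proof of the proposition}
Let $\beta_n\to\mathrm{Id}$, and let $t_n\in\R$ be arbitrary. Put $\psi_n:=\varphi\circ\beta_n^{-1}$ and $w_n:=[D\psi_n:D\varphi]_{t_n}$. We must show that $\dist(w_n\xi,\C\xi)\to0$.

\emph{Step 1: $\sL\sR(w_n\xi)\to0$.} The canonical trace-preserving extension of $\beta_n$ to $\cM$ sends $\lambda(t_n)$ to $w_n\lambda(t_n)$. These extensions converge to the identity (see \cite[\S12]{HS}), so $\|\beta_n(x)-x\|_2\to0$ for $x\in\cM\cap L^2(\cM)$. Fix $m$ and the $y_j$ of Lemma \ref{L-spread}. Take $n$ so large that $\beta_n$ moves $p$ and each $y_j$ by at most $1/m$ in $2$-norm.

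Choose a finite dimensional subalgebra $F\subseteq p\cM_1p$ containing unitaries $y_j'$ and $u$ within $1/m$ of $y_j$ and $\lambda(t_n)p$, respectively. For $x\in\mathcal U(F)$ we have $\|\beta_n(y_j'x)-y_j\beta_n(x)\|_2\le2/m$. Invariance of the Haar measure on $\mathcal U(F)$ and Lemma \ref{L-spread} give
\[
\int\|\bar\sL\beta_n(x)\|_2^2\,dx=\frac1m\sum_j\int\|\bar\sL\beta_n(y_j'x)\|_2^2\,dx\le\frac{12}m .
\]
So there is $x$ for which $a:=\beta_n(ux)$ and $b:=\beta_n(x)$ satisfy $\|\bar\sL a\|_2^2+\|\bar\sL b\|_2^2\le24/m$. Here $aa^*=bb^*=\beta_n(p)$ is within $1/m$ of $p\in\mathcal D$, and $ab^*=\beta_n(u)$ is within $2/m$ of $w_n\lambda(t_n)p$. By Lemma \ref{L-Cotlar},
\[
\|\sL\sR(w_n\xi)\|=\|\sL\sR(w_n\lambda(t_n)p)\|_2\le C'm^{-1/2}
\]
for a universal constant $C'$. This proves Step 1.

\emph{Step 2: $w_n$ asymptotically commutes with $\mathcal Y$.} Let $v$ have degree $\gamma$. Then $\sigma^{\psi_n}_{t_n}(v)=\gamma^{it_n}w_nvw_n^*$ and $\sigma^{\psi_n}_{t_n}(\beta_n(v))=\gamma^{it_n}\beta_n(v)$. Hence
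\[
\|w_nvw_n^*-v\|_{\psi_n}\le2\|v-\beta_n(v)\|_{\psi_n}\to0 .
\]
The state $\varphi(w_n^*\,\cdot\,w_n)=\varphi\circ\sigma^{\psi_n}_{-t_n}$ is within $\|\varphi-\psi_n\|\to0$ of $\psi_n$. Writing $\rho(v)$ for the bounded operator $x\xi\mapsto xv\xi$, we conclude that
\begin{equation}\label{Eq-commute}
\|(v-\rho(v))w_n\xi\|\to0\qquad(v\in\mathcal Y).
\end{equation}

\emph{Step 3.} Let $\mathcal W$ be the closed span of the reduced words that begin and end in $M_1\ominus D$. Up to a scalar factor in the norm of each summand,
\[
L^2(M)=L^2(Y)\oplus\bigoplus_{e,f}L^2(Y)e\otimes e\mathcal Wf\otimes fL^2(Y),
\]
where $e,f$ run over the minimal projections of $D$. For $v\in\mathcal Y$, the operators $v$ and $\rho(v)$ preserve each summand and act on the first and last legs, respectively. Let $P$ be the projection of $L^2(Y)$ onto $(D\xi)^\perp$, and write $y^\circ:=Py\xi$. Then $\sL\sR$ is $P$ on $L^2(Y)$ and $P\otimes1\otimes P$ on the other summands. By Step 1, the $(e,f)$-component of $w_n\xi$ is
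\[
e\xi\otimes\zeta_n\otimes f\xi+e\xi\otimes\zeta_n'+\zeta_n''\otimes f\xi+o(1),
\]
where $\zeta_n'\in e\mathcal Wf\otimes P(fL^2(Y))$ and $\zeta_n''\in P(L^2(Y)e)\otimes e\mathcal Wf$. Applying $P\otimes1\otimes P$ in Eq.\eqref{Eq-commute} gives
\[
(ve)^\circ\otimes\zeta_n'-\zeta_n''\otimes(fv)^\circ\to0\qquad(v\in\mathcal Y).
\]

By Eq.\eqref{Eq-three} there are $v_1,v_2\in\mathcal Y$ such that $(v_1e)^\circ,(v_2e)^\circ$ are linearly independent and both $(fv_k)^\circ$ are non-zero. Then $\zeta_n''$ approaches each of the two subspaces $(v_ke)^\circ\otimes e\mathcal Wf$, which make a positive angle. Hence $\zeta_n''\to0$, and so $\zeta_n'\to0$. Applying $P\otimes1\otimes1$ in Eq.\eqref{Eq-commute} with $v=v_1$ now gives $\zeta_n\to0$.

Thus $\dist(w_n\xi,D\xi)\to0$, which finishes the proof if $D=\C$. Otherwise, freeness shows that the kernel of $f_0-\rho(f_0)$ on the finite dimensional space $D\xi$ is $\C\xi$. Eq.\eqref{Eq-commute} with $v=f_0$ then gives $\dist(w_n\xi,\C\xi)\to0$. \qed

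\end{document}
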